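\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{prop}[theorem]{\sc Proposition}
\newtheorem{coroll}[theorem]{\sc Corollary}
\newtheorem{klemma}[theorem]{\sc Key-lemma}
\newtheorem*{thmA}{\sc Theorem A}
\newtheorem*{thmB}{\sc Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{\sc Definition}
\newtheorem{example}[theorem]{\sc Example}
\numberwithin{equation}{section}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\Nat}{\operatorname{Nat}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cupp}{\mathrm{cup}}
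\newcommand{\capp}{\mathrm{cap}}
\newcommand{\Tetra}{\mathscr{T}etra}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}

\title{\sc The Gerstenhaber-Schack cohomology of a finite-dimensional Hopf algebra in characteristic zero is even and finitely generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\maketitle
{\footnotesize
\begin{center}{\parbox{4.5in}{{\sc Abstract.}
Let $A$ be a finite-dimensional Hopf algebra over an algebraically closed field of characteristic zero. Its Gerstenhaber-Schack cohomology is the Ext algebra of the unit in the braided category of tetramodules.

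We prove that the Ext algebra of the unit in any braided finite tensor category over such a field is finitely generated and vanishes in odd degrees. This gives the finite generation conjecture of Etingof and Ostrik for all finite tensor categories in characteristic zero. It also shows that every first order deformation of $A$ comes from twisting, and that the Hopf algebras of a given dimension have only finitely many categories of tetramodules.
}}
\end{center}
}

\section*{\sc Introduction}
By a theorem of Taillefer [Tai], the deformation cohomology $H^\bullet_{\rm GS}(A,A)$ of a Hopf algebra $A$ [GS] is $\Ext^\bullet(A,A)$ in the category $\Tetra(A)$ of tetramodules. Shoikhet [Sh1] made $\Tetra(A)$ a 2-fold monoidal category in order to obtain operations on this cohomology. The expected homotopy 3-algebra was constructed later, for Hopf algebras in [Sh2] and for conilpotent bialgebras in [GY]. For a finite-dimensional Hopf algebra the 2-fold monoidal structure amounts to a braiding, and we use it here to control the cohomology itself.

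\begin{thmA}
Let $\C$ be a finite tensor category over an algebraically closed field of characteristic zero.
\begin{itemize}
\item[1.] The algebra $\Ext^\bullet_\C(\one,\one)$ is finitely generated, and each $\Ext^\bullet_\C(X,Y)$ is a finitely generated module over it.
\item[2.] If $\C$ is braided, then $\Ext^n_\C(\one,\one)=0$ for all odd $n$.
\end{itemize}
\end{thmA}

\begin{thmB}
For a finite-dimensional Hopf algebra $A$ over such a field, $H^\bullet_{\rm GS}(A,A)$ is finitely generated and vanishes in odd degrees. Up to isomorphism, every first order deformation of $A$ is the sum of a twist of the product and a twist of the coproduct. For $A$ of a given dimension, the categories $\Tetra(A)$ fall into finitely many braided equivalence classes.
\end{thmB}

Part 1 of Theorem A is the characteristic zero case of a conjecture of Etingof and Ostrik [EO], modelled on the theorem of Friedlander and Suslin [FrS]. It was known for particular classes, notably small quantum groups [GK], pointed Hopf algebras over abelian groups [AAPW], and certain duals and centres [NP]; see [Be] for a recent discussion. Theorem B extends the rigidity theorem of \c{S}tefan [St] for semisimple Hopf algebras. Twisting has to be allowed, since there are infinite families of a given dimension [Ge], even modulo twists of the product [EG]. We prove nothing in positive characteristic, where part 2 is false.

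The proof degenerates a braided category to a Koszul one by means of Frobenius weights.

Section 1 reduces the problem to categories generated by a ``Steinberg object'', and expresses their link invariants through ordinary traces of braids.

Section 2 makes a Frobenius element act. The method is the one Drinfeld used for Kashiwara's conjecture [Dr2].

Section 3 constructs the degeneration. Semisimplifying all braid group representations at once is an idea of Godfard [Go], who carried it out for fusion categories by Hodge theory. Here the local monodromy need not be finite, and the main difficulty is to show that duals survive in the limit.

Section 4 proves that the limit is Koszul, using complete families of curves.

Section 5 treats Koszul braided categories and deduces the two theorems.

\section{\sc Steinberg objects and tangles}
\subsection{\sc Definition}
We use the language of [EGNO]. Ground fields are algebraically closed and contain a fixed copy of $\Qb\subset\mathbb{C}$. The letter $L$ runs over simple objects, $P_L$ is the projective cover, and $\FP$ is the Frobenius-Perron dimension. We write $V^n$ for $V^{\otimes n}$.

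Say that a finite tensor category {\it has property} (F) if $\Ext^\bullet(\one,\one)$ is finitely generated and even, and each $\Ext^\bullet(\one,Y)$ is finitely generated over it. This depends only on the abelian category and the object $\one$, and is insensitive to field extensions.

Let $\B$ be a finite ribbon category, with twist $\theta$ and squared braiding $M$. Denote by $N_X$ the logarithm of the unipotent part of $\theta_X$. For $h\in\End(X)$, let $C(X,h)_Y\in\End(Y)$ be the partial trace over $X$ of $M_{Y,X}(1\otimes h)$, and put $C(X)=C(X,\id)$. Partial traces are additive along the radical filtration, so
\begin{equation}\label{add}
C(X,h)=\sum_L\tr\bigl(h\mid\Hom(P_L,X)\bigr)\,C(L).
\end{equation}
The map $X\mapsto C(X)_L$ is a character of the Grothendieck ring. If $X$ is projective, then $C(X)$ factors through projectives, and so it is nilpotent on every non-semisimple block.

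\begin{defn}
A {\it Steinberg pair} $(\B,V)$ is a unimodular finite ribbon category with a self-dual simple projective object $V$, such that every $P_L$ is a summand of some $V^n$, $n\ge1$, and $C(X)_V=\FP(X)$ for all $X$.
\end{defn}

The projective objects of a unimodular ribbon category carry a modified trace $\tau$ [GKP]. It is cyclic, non-degenerate, and compatible with left and right partial traces. In a Steinberg pair we normalize it by $\tau(\id_V)=1$. Cutting a Hopf link along either component, we get for projective $X$
\begin{equation}\label{Tr}
\Tr(h):=\sum_L\FP(L)\tr\bigl(h\mid\Hom(P_L,X)\bigr)=C(X,h)_V=\tau\bigl(h\,C(V)\bigr).
\end{equation}

\begin{prop}\label{reduction}
If every Steinberg pair has property {\rm (F)}, then Theorem A holds.
\end{prop}
\begin{proof}
First let $\mathcal{M}$ be a modular category, not necessarily semisimple. The map $X\mapsto C(X)$ is injective on the Grothendieck algebra [Shi1, Shi2]. The element $\rho=\sum\FP(L)P_L$ satisfies $X\rho=\FP(X)\rho$, so $C(\rho)$ is a nonzero multiple of a nonzero idempotent. A simple $V$ with $C(\rho)_V\ne0$ is projective, and $C(X)_V=\FP(X)$ (compare [GR]). The Hopf link identity shows that $C(V)/\tau(\id_V)$ is the same for all such $V$. Hence $V$ is unique, and so it is self-dual. The tensor subcategory generated by $V$ contains $P_L\subset L\otimes V^2$ together with $L$. It is therefore a sum of blocks, and forms a Steinberg pair with $V$. Thus $\mathcal{M}$ has (F).

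Now let $\C$ be arbitrary. Its centre $\Z(\C)$ is unimodular. Let $\mathcal{D}$ be the ribbon extension of $\Z(\C)$, as in [RT]. An object of $\mathcal{D}$ is an object of $\Z(\C)$ with a square root of Drinfeld's natural automorphism $(uS(u))^{-1}$. As an abelian category $\mathcal{D}=\Z(\C)\oplus\Z(\C)$, so it is unimodular and has the same $\Ext^\bullet(\one,\one)$. A unimodular ribbon category is spherical, so $\Z(\mathcal{D})$ is modular [Shi3].

Finite generation descends along surjective tensor functors, by adjunction [NP]. We apply this to $\Z(\mathcal{D})\to\mathcal{D}\to\Z(\C)\to\C$. Evenness descends from $\Z(\mathcal{D})$ to $\mathcal{D}$, and from $\Z(\C)$ to a braided $\C$, because a braided category is a retract of its centre.
\end{proof}

From now on $(\B,V)$ is a Steinberg pair with $V\neq\one$.

\subsection{\sc A trace formula}
On $V^{n+1}$ write $M_{V,V^n}=xy$, where $x$ is the squared braiding of the first two strands. Thus $y$ winds the first strand around the last $n-1$. As $y$ is invertible, it satisfies a relation $1=\sum_{j\ge1}c_jy^j$.

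\begin{lemma}\label{trace}
There are framed braids $b_{n,j}$, independent of $\B$, such that for any such relation and any $h\in\End(V^n)$
$$\FP(V)\,\tau(h)=\sum_{j\ge1}c_j\Tr\bigl((h\otimes1)\,b_{n,j}\bigr).$$
\end{lemma}
\begin{proof}
Let $\Phi_j\in\End(V)$ be the partial trace of $xy^j(1\otimes h)$ over the last $n$ strands. Then $\sum c_j\Phi_j=\Phi_0=C(V)_V\,\tau(h)$. For $j\ge1$, straighten the first strand. The second strand now runs around it once, and the cable of the remaining strands runs around it $j$ times in the same direction. So the diagram is the closure, around this axis, of $(h\otimes1)b_{n,j}$ for a framed braid on $1+j(n-1)$ strands. Apply \eqref{Tr}.
\end{proof}

Consider the morphisms of $\B$ spanned by oriented framed tangles coloured by $V$. Call such a morphism {\it negligible} if every $(1,1)$-tangle built around it has value $0$. Let $\T$ be the quotient by the negligible morphisms, and put $\A_n=\End_\T(V^n)$, with all ends oriented upwards. Both $\tau$ and $\Tr$ are defined on $\A_n$, and $\tau$ is non-degenerate there.

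\begin{coroll}\label{detect}
\begin{itemize}
\item[1.] The values of $(1,1)$-tangles are determined by the values of $\Tr$ on framed braids.
\item[2.] If $0\ne T\in\A_n$, then $\Tr((T\otimes1)b)\ne0$ for some braid $b$ on $n'\ge n$ strands.
\item[3.] Negligible endomorphisms of $V^n$ lie in the radical of the algebra spanned by tangles.
\end{itemize}
\end{coroll}
\begin{proof}
By Alexander's theorem, a tangle with upward ends is a partial closure of a braid. So Lemma \ref{trace} gives 1 and 2; to compare two categories, use a relation on $y$ valid in both. For 3, note that $\Tr$ is a positive combination of characters of modules whose sum is faithful.
\end{proof}

\subsection{\sc A splitting lemma}
A morphism $F$ is {\it split} if $F=FgF$ for some $g$. The counting argument below is adapted from Etingof and Penneys [EP].

\begin{lemma}\label{split}
Let $V$ be an object of a $k$-linear ribbon category with $\End(V)=k$. Suppose that the pairings $\Hom(X,V)\times\Hom(V,X)\to k$ are non-degenerate, that the partial traces $\tau\colon\End(X\otimes V)\to k$ satisfy $\tau(Fh)=\tau(hF)$, and that $\dim\Hom(X^n,Y^n)$ grows at most exponentially. Then $f\otimes\id_V$ is split for every morphism $f\colon X\to Y$.
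\end{lemma}
\begin{proof}
Put $F=f\otimes\id_V$. By rigidity, $\tau$ gives a perfect pairing between morphisms $X\otimes V\to Y\otimes V$ and morphisms $h$ in the opposite direction. The annihilator of the space $\{FgF\}$ is $\{h\mid FhF=0\}$. If $F$ is not split, there is therefore an $h$ with $FhF=0$ and $\tau(hF)=1$.

Define $h_n\colon Y^n\otimes V\to X^n\otimes V$ by carrying each factor in turn over the others to $V$, applying $h$, and carrying it back. Lift each $\pi\in S_n$ to a braid $b_\pi$, and consider the numbers
$$\tau\bigl((b_{\pi'}^{-1}\otimes1)\,h_n\,(f^{\otimes n}b_\pi\otimes1)\bigr).$$
For $\pi=\pi'$ we get $\tau(hF)^n=1$. For $\pi\ne\pi'$ some loop of the diagram carries at least two copies of $f$. Sliding them along the loop produces $FhF$, and we get $0$. So the $n!$ morphisms $f^{\otimes n}b_\pi$ are linearly independent, a contradiction.
\end{proof}

In particular, the lemma applies to $\T$.

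\section{\sc The Galois action and weights}
\subsection{\sc Systems on curves}
For a smooth family of curves $\Sigma\to S$ over $\Qb$, let $F_n(\Sigma)$ be the variety of $n$-tuples of distinct points of a fibre, each with a nonzero tangent vector. Let $a$ of the points collide; we call them a {\it cluster}. Specializing a local system on $F_n(\Sigma)$ along this boundary divisor gives a local system on $F_{n-a+1}(\Sigma)\times F_a(\mathbb{A}^1)$. Points of such products, and of their iterates, are {\it tangential} base points, and points of $F_n(\Sigma)$ are {\it ordinary}. All base points are taken over $\Qb$.

In Deligne's description (see [FiS, \S11]), the associator, braiding and twist make $Z_1\otimes\dots\otimes Z_n$ a local system of objects on $F_n(\mathbb{A}^1)$, compatibly with specialization. The monodromy around a cluster is its twist.

Let $\V\subset\B$ be the full subcategory of the objects $V^n$, $n\ge0$, taken at all base points.

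\begin{defn}
A {\it system} on $\Sigma$ is a collection of local systems $\W(Z_1,\dots,Z_n)$ on $F_n(\Sigma)$, multilinear and functorial in the labels $Z_i\in\V$, with coherent isomorphisms of three kinds. They permute the points, delete a point labelled by $\one$, and identify the specialization along a cluster with $\W(\dots,Z_i\otimes\dots\otimes Z_j,\dots)$. We write $\W_n=\W(V,\dots,V)$.
\end{defn}

On a single surface a system is a linear functor on the skein category of $\V$ (see [Co]).

\begin{example}
The system $T=\Hom(V,Z_1\otimes\dots\otimes Z_n)$ on $\mathbb{A}^1$.
\end{example}

\begin{example}\label{skein}
Let $\Sigma\to S$ be proper of genus $g$, with a section $y$ carrying a nonzero tangent vector. The {\it skein system} assigns to a labelled configuration the space of $\V$-coloured ribbon graphs in the thickened fibre which join $V$, placed at $y$, to this configuration, modulo the local relations of $\V$. It is freely generated by a flat section of $\W_1$ along $y$. This section is nonzero, as one sees by embedding the thickened fibre in $\mathbb{R}^3$.

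All $V^n$ are summands of multiples of one object. So a graph may be assumed to cross each of the $2g$ cuts of the surface once, with this colour, and the stalks are finite-dimensional. The same argument gives finite generation over a ring.
\end{example}

For each $s$, fix a smooth proper family $\Sigma_s\to S_s$ over a smooth projective base of dimension $s$, with two disjoint sections $x,y$, such that $S_s\to\mathcal{M}_{g,2}$ is finite. One obtains such families by iterating Kodaira's construction [HM, \S2F]. Let $\widetilde S_s\to S_s$ be the $\mathbb{G}_m^2$-bundle of tangent vectors at $x$ and $y$, and let $\W^s$ be the skein system over $\widetilde S_s$.

Specialization is an algebraic operation. Hence, when the coefficients are finite, or $\ell$-adic with bounded monodromy, all these structures can be conjugated by a Galois automorphism $\sigma$ fixing the varieties involved. This changes the associator, braiding and twist of $\B$, but not the abelian category or the bifunctor $\otimes$. It is Drinfeld's action [Dr1]. By the universal property, skein systems go to skein systems.

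\subsection{\sc Choice of a Frobenius element}
We shall need infinitely many local systems, and no single prime need be good for all of them. We therefore use an ultraproduct.

Suppose we are given, for $i\ge1$, primes $\ell_i\ne p_i$, an isomorphism $\Qb_{\ell_i}\cong\mathbb{C}$, and a lift $\sigma_i\in\operatorname{Gal}(\Qb/\mathbb{Q})$ of the geometric Frobenius of a finite field $\mathbb{F}_{q_i}$ of characteristic $p_i$. Suppose that $p_i\to\infty$, and that each number field is fixed by $\sigma_i$ for large $i$. Let $k$ be a non-principal ultraproduct of the fields $\Qb_{\ell_i}$, and put $\sigma=(\sigma_i)$, $q=(q_i)$.

A local system $\LL$ over $k$ is represented by a sequence of local systems over the $\Qb_{\ell_i}$. Call it {\it good} if, for almost all $i$, the closure of its monodromy group is a profinite group of order prime to $p_i$. Good local systems are closed under subquotients, extensions, tensor products and specialization. They have conjugates $\LL^{(m)}$ by $\sigma^m$, $m\in\mathbb{Z}$, with the same stalks. Call $\LL$ {\it admissible} if it is good and has the same semisimplification as $\LL^{(1)}$.

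\begin{prop}\label{frob}
Let $(\B',V')$ be a Steinberg pair over any ground field. The above data, and a Steinberg pair $(\B,V)$ over $k$, can be chosen so that:
\begin{itemize}
\item[1.] $\B$ has {\rm (F)} if and only if $\B'$ does;
\item[2.] the conjugates $\B^{(m)}$ are Steinberg pairs with the same scalars $C(X)_L$;
\item[3.] all the local systems $\Hom(P_L,V^n)$ and $\W^s_n$ are admissible.
\end{itemize}
\end{prop}
\begin{proof}
Fix the dimensions occurring in $\B'$. A finite abelian category with a biexact bifunctor and an object $\one$ is given by a basic algebra, a bimodule and a module, that is, by a point of a scheme $\mathfrak{Y}$ of finite type over $\mathbb{Z}$. Adding the unit constraints, associator, braiding and twist gives a scheme $\mathfrak{X}\to\mathfrak{Y}$ of finite type. Galois conjugation acts on its points over finite rings and preserves the fibres.

Let $\mathfrak{Y}'$ be the closure over $\Qb$ of the point of $\mathfrak{Y}$ given by $\B'$. The Steinberg pairs over $\mathfrak{Y}'$ form a constructible set. Let $Z$ be an irreducible component of its closure containing $\B'$.

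Fix $i$. Spread $Z$ out over a number ring, and shrink it so that the following hold. It is smooth, meets no other component, and avoids the first $i$ of its proper subvarieties over $\Qb$. The duality morphisms and the decompositions of the $P_L\otimes P_{L'}$ exist \'etale locally on it. Distinct characters of the Grothendieck ring stay distinct modulo each prime. Finally, the first $i$ of the local systems in 3 are free $\mathcal{O}(Z)$-modules.

The coefficients of the characteristic polynomials of these $i$ representations generate a finitely generated subring of $\mathcal{O}(Z)$. After further shrinking it defines a smooth map $Z\to Q$, with $Q$ smooth. Choose a closed point of $Z$ of odd residue characteristic $\ell$, and let $\widehat Z\to\widehat Q=\operatorname{Spf}W[[u_1,\dots,u_r]]$ be the completions. Choose a prime $p>i$, $p\ne\ell$, of good reduction for the varieties involved, and not dividing the orders of the $i$ monodromy groups at the closed point. Let $\sigma_i$ be a power of a Frobenius at $p$ fixing this point, these varieties and the first $i$ number fields.

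The conjugate of a $\overline{\mathbb{Z}}_\ell$-point of $\widehat Z$ is congruent to it. So its zigzag morphisms are invertible and its scalars $C(X)_L$ are unchanged. Its twist is a profinite power of the old one, and it is again a Steinberg pair. Hence $\sigma_i$ acts on $\widehat Z$, and on $\widehat Q$.

We claim that its fixed scheme in $\widehat Q$ is finite modulo $\ell$. Otherwise there is a non-constant fixed point over some $\mathbb{F}[[u]]$, with $\mathbb{F}$ finite. Lift it to $\widehat Z$. We get representations over $\mathbb{F}((u))$ of geometric fundamental groups in characteristic $p$, with Frobenius invariant semisimplifications. Their irreducible constituents extend to arithmetic fundamental groups. By de Jong's conjecture, proved for $\ell\ne2$ by Gaitsgory [Ga], such constituents have finite geometric monodromy. So the characteristic polynomials are constant, a contradiction.

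The fixed scheme is nonempty and is cut out by $r$ equations, so it is finite and flat over $W$. (This is the argument of [Dr2].) Lift a $\overline{\mathbb{Z}}_\ell$-point of it to a point $\B_i$ of $\widehat Z$, and put $\B=(\B_i)$. Then 2 and 3 hold. Moreover $\B$ lies over the generic point of $Z$, and hence over that of $\mathfrak{Y}'$. This gives 1.
\end{proof}

We fix such a pair $(\B,V)$ until the end of Section 4. We are free to replace $\sigma$ by a power.

\subsection{\sc Weights}
A {\it Weil sheaf} is a good local system with an isomorphism to its conjugate. An eigenvalue $(\alpha_i)$ of $\sigma$ on a stalk has {\it weight} $(2\log_{q_i}|\alpha_i|)$, an element of an ordered extension of $\mathbb{R}$. Good local systems are tame. For almost all $i$ they pass to characteristic $p_i$, compatibly with specialization and cohomology, and so do constructible sheaves built from them. The theorems of Lafforgue [La, VII.7--8] and Deligne [De, 3.4.1, 1.8.4, 3.3.1] give the following.
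\begin{itemize}
\item[(W1)] A Weil sheaf has a filtration with pure quotients of increasing weights, and it is a direct sum according to the weights modulo $\mathbb{Z}$. A pure sheaf is semisimple as a local system.
\item[(W2)] On the specialization of a pure sheaf of weight $w$, the logarithm $N$ of the unipotent local monodromy has weight $-2$, and $N^j$ maps the part of weight $w+j$ isomorphically onto the part of weight $w-j$. Hence, if $\LL$ has weights in $[a,b]$ and $N^{d+1}=0$ on its semisimplification, then its specialization has weights in $[a-d,b+d]$, and $\ker N$ has weights $\le b$.
\item[(W3)] On a proper variety, $H^j$ of a constructible Weil sheaf of weights $\le0$ has weights $\le j$.
\end{itemize}
We apply these statements also to filtered unions of Weil sheaves.

\subsection{\sc The canonical lattice}\label{lattice}
An {\it exponential polynomial} is a function $\mathbb{Z}\to k$ in the span of the functions $m^r\alpha^m$. Let $\sigma$ act on them by the shift $m\mapsto m+1$. Those of integer weights form a graded ring $R=R_0[t^{\pm1}]$, where $R_0$ has weight $0$ and $t=q^{-m/2}$ has weight $-1$. Put $O=R_0[t]$.

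If $U$ is a finite-dimensional vector space, every $\sigma$-stable $O$-lattice in $U\otimes R$ has the form
\begin{equation}\label{rees}
\bigoplus_a F_aU\otimes t^aR_0
\end{equation}
for a finite increasing filtration $F$. Indeed, a $\sigma$-stable $R_0$-submodule of $U\otimes R_0$ is generated by its invariants. Modulo $t$, the piece $\operatorname{gr}_aU\otimes t^aR_0$ has weight $-a$.

Let $\LL$ be admissible. All its conjugates factor through one finite-dimensional $\sigma$-stable quotient of the group algebra, namely the quotient by a power of the annihilator of the semisimplification. So the monodromy of $\LL^{(m)}$ is an exponential polynomial in $m$, and the conjugates assemble into a union of Weil sheaves. By (W1) its part of integer weights is a subsheaf $\LL_R$, with stalks $\LL\otimes R$. Let
$$\Lambda(\LL)\subset\LL_R$$
be the subsheaf of weights $\le0$. Its stalk at an ordinary point is $\LL\otimes O$. The quotient $\Lambda/t\Lambda$ is pure of weight $0$ and has the same irreducible constituents as $\LL$. At a tangential point the stalk of $\Lambda$ has the form \eqref{rees}, and (W2) governs the jumps of $F$.

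\section{\sc The degeneration}
\subsection{\sc The Key-lemma}
Fix morphisms $\cupp\colon\one\to V^2$ and $\capp\colon V^2\to\one$ whose zigzag in $\B$ equals $1$. Let $z(m)$ be their zigzag in $\B^{(m)}$; then $z\in R$. Let $d\geq 0$ be the largest integer such that $N_{V^a}^d\ne0$ in $\A_a$ for some $a\ge1$.

\begin{klemma}\label{key}
One has $z(m)=\alpha^m$, where $\alpha$ has weight at least $2d$.
\end{klemma}
\begin{proof}
{\it Step 1: Frobenius acts on $\T$.} By Corollary \ref{detect} and admissibility, $(1,1)$-tangles have the same values in all $\B^{(m)}$. On powers of $V$, the constraints of $\B^{(m)}$ are linear combinations of braids of $\B$, and conversely. The duality morphisms differ by scalars. So tangles span the same spaces of morphisms for all $m$. The negligible ideal is also the same, being the largest tensor ideal not containing $\id_V$.

Send each tangle evaluated in $\B$ to the same tangle evaluated in $\B^{(1)}$, with $\cupp$ as coevaluation in both. This is an automorphism $\varphi$ of $\T$ which commutes with $\otimes$ and acts on braids as $\sigma$. Its $m$-th power is the corresponding map for $\B^{(m)}$. As $\varphi^m(\capp)=\capp/z(m)$, we get $z(m)=\alpha^m$. Denote the weight of $\alpha$ by $2\delta$.

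With braids acting by conjugation, $\A_n$ is now a Weil sheaf of algebras on $F_n(\mathbb{A}^1)$. The functional $\Tr$ is invariant, and tensor products are equivariant maps into specializations.

\smallskip
{\it Step 2: $\A_n$ has weights $\le0$.} Let $\A_n'\subset\A_n$ be the span of the braids. It is generated by $1$ under left multiplication, so its weights are integers by (W1). Its quotient by the radical is a sum of sheaves $\End(U)$ with $U$ irreducible, and is pure of weight $0$.

By Corollary \ref{detect}, a nonzero element of $\A'_n$ has a nonzero image in the specialization of some $\A'_{n'}/\mathrm{rad}$ along one cluster. As $(\operatorname{ad}N)^{2d+1}=0$, it follows from (W2) that every $\A'_n$ has weights $\ge-2d$. Its specializations along one cluster then have weights $\ge-4d$. By the same corollary, every nonzero $T\in\A_n$ pairs non-trivially, under $\Tr$, with such a specialization. So the weights of $\A_n$ are integers $\le4d$, for all $n$.

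Let $T\in\A_n$ be an eigenvector of weight $w$. Then $T^{\otimes r}\ne0$, because the tensor ideal generated by $T$ contains $\id_V$. This element lies in the specialization of $\A_{nr}$ along $r$ clusters, and commutes with their twists. By (W2), $rw\le4d$ for all $r$. So $w\le0$.

\smallskip
{\it Step 3: an ideal of weight $-2\delta$.} Choose $X_1=V^a$ such that $N_1=N_{X_1}$ has $N_1^d\ne0$ in $\T$. By Corollary \ref{detect}, $(N_1^d\otimes1)b$ is not nilpotent on some $\Hom(P_L,V^{n'})$, for some braid $b$. This space is a summand of $\Hom(V^r,V^{n'})=\Hom(\one,V^n)$, where $n=n'+r$. So $\Hom(\one,V^n)$ has a composition factor $U$, a simple $\A_n$-module, on which $N_1^d\ne0$. Write $V^n=X_1\otimes X_2$ and $N_2=N_{X_2}$. The ribbon axiom gives
\begin{equation}\label{equal}
N_1=N_2\quad\text{on }U.
\end{equation}

For an irreducible character $\chi$ of $\A_n$, define $s_\chi\in\A_n$ by $\tau(s_\chi f)=\chi(f)$. It is central and generates a minimal two-sided ideal. The lines $ks_\chi$ are permuted by $\varphi$, so we may assume $\varphi(s_\chi)=\mu_\chi s_\chi$. We claim that $\mu_\chi=\alpha^{-1}$ for the character of $U$.

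Let $\tau_m$ and $h_m$ be the modified trace and the operator $C(V)$ of $\B^{(m)}$, on $V^n$. Then $\tau_m=\tau(\zeta_m\,\cdot\,)$ for a central unit $\zeta_m$ of $\End_\B(V^n)$. Let $\zeta_m(e)$ be its eigenvalue on the block with idempotent $e$. By \eqref{Tr}, $h_0$ is killed by the radical and $h_m=\zeta_m^{-1}h_0$. Hence
$$\tau(h_mf)=\sum_e\zeta_m(e)^{-1}\Tr(ef),\qquad \tau_m(h_0e)=\zeta_m(e)\Tr(e).$$
So $\zeta_m(e)$ and its inverse are both exponential polynomials. After passing to a power of $\sigma$, each $\zeta_m(e)$ is therefore an exponential.

Write $\Tr(ef)=\sum_\chi c_{\chi,e}\,\chi(f)$ for tangles $f$, with $c_{\chi,e}\ge0$. The equality $h_m=\varphi^m(h_0)$ in $\A_n$ reads
$$\mu_\chi^m\sum_ec_{\chi,e}=\sum_ec_{\chi,e}\,\zeta_m(e)^{-1}.$$
Distinct exponentials are linearly independent. So $\mu_\chi^m=\zeta_m(e)^{-1}$ whenever $c_{\chi,e}>0$.

The module $U$ occurs in the block $e$ of $P_\one$. An endomorphism of $V^n$ of the form $V^n\to\one\to V^n$ lies in the socle of this block and can be written as $g\circ\cupp\circ\capp\circ g'$. By cyclicity, $\tau_m=z(m)\tau$ on such endomorphisms, and $\tau$ does not vanish on all of them. So $\zeta_m(e)=z(m)$, which proves the claim.

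Let $J\cong\End(U)\,s_\chi$ be the corresponding ideal. The quotient $\End(U)$ of $\A_n$ has weights $\le0$ and is self-dual, so it is pure of weight $0$. Thus $J$ is pure of weight $-2\delta$.

\smallskip
{\it Step 4: comparison of weights.} Specialize along the clusters $X_1$ and $X_2$, and consider the nonzero subspace
$$J'=N_1^dJN_1^d=N_2^dJN_2^d.$$
After the first specialization, $J$ has weights $\ge-2\delta-2d$. By \eqref{equal}, $\operatorname{ad}N_2$ vanishes on the pure graded pieces, so the second specialization does not change the weights. Hence $J'$ has weights $\ge-2\delta-2d$.

Now embed $J'$ in $\A_{n+2}=\End_\T(V\otimes X_1\otimes X_2\otimes V)$, and put $u=N_1^dN_2^d$. By Lemma \ref{split}, $\id_V\otimes N_1^d$ and $N_2^d\otimes\id_V$ are split. Their splittings act on disjoint sets of strands, and so they commute. It follows that $J'\subset u\A_{n+2}u$.

By Step 2 and (W2), the specialization of $\A_{n+2}$ along $X_1$ and $X_2$ has weights $\le4d$. As $u$ has weight $-4d$, the subsheaf $u\A_{n+2}u$ has weights $\le-4d$. The space $J'$ lies in its specialization along the cluster $X_1\otimes X_2$, and commutes with the twist of that cluster. So $J'$ has weights $\le-4d$. The two estimates give $\delta\ge d$.
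\end{proof}

\subsection{\sc Bounded morphisms}
The conjugates of $\V$ form an $R$-linear ribbon category $\V_R$. Its morphism spaces are those of $\V$ tensored with $R$, and composition and $\otimes$ do not depend on $m$. Consider a system $\W$ satisfying
\begin{itemize}
\item[$(*)$] each $\W_n$ is admissible, and $N_{V^2}^{d+1}=0$ on its semisimplification.
\end{itemize}
By part 3 of Corollary \ref{detect}, the system $T$ satisfies $(*)$. Call a morphism $V^a\to V^b$ of $\V_R$ {\it bounded on $\W$} if it maps $\Lambda(\W_{a+n})$ into $\Lambda(\W_{b+n})$ for all $n$. Braids are bounded, since $\Lambda$ is a subsheaf.

\begin{lemma}\label{bounded}
Let $\W$ satisfy $(*)$.
\begin{itemize}
\item[1.] The morphisms $t^d\cupp$ and $t^d\capp$ are bounded, and their zigzag is a unit of $O$.
\item[2.] If $V^a$ is taken at an ordinary point, all elements of $\Hom(V,V^a)\otimes O$ and $\Hom(V^a,V)\otimes O$ are bounded.
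\end{itemize}
\end{lemma}
\begin{proof}
At a tangential point with one cluster $V^2$, the jumps of the filtration \eqref{rees} lie in $[-d,d]$. So $t^d\cupp$ and $t^d\capp$ are bounded. Taking $\W=T$, we get $t^{2d}z\in O$. By the Key-lemma, $t^{2d}z$ is then an exponential of weight $0$. This proves 1, and shows that all tangles are bounded when we use these rescaled duality morphisms.

Let $p$ be the projector onto the blocks on which $C(V)$ has the eigenvalue $\FP(V)$. It does not depend on $m$, by Proposition \ref{frob}. It is a polynomial in $C(V)$, so it is bounded. These blocks are semisimple and include that of $V$.

Specialize $\Lambda/t\Lambda$ along the cluster $V^a$. The image of $p$ is a direct summand with $N=0$, so by (W2) it has weight $0$. Thus on the image of $p$ the filtration \eqref{rees} is trivial, and the lattice is the constant one. Its $V$-isotypic summand is $\Hom(V,V^a)\otimes\W_{n+1}\otimes O$, which gives 2.
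\end{proof}

Let $\V_O\subset\V_R$ consist of the morphisms bounded on $T$. It is a $\sigma$-stable ribbon subcategory. The rescaled dualities identify its morphism spaces, apart from $\End(\one)=O$, with the lattices $\Lambda(T_n)=\Hom_{\V_O}(V,V^n)$. So its morphisms are bounded on every system satisfying $(*)$. By part 2 of the lemma, the pairing between $\Hom_{\V_O}(V^n,V)$ and $\Hom_{\V_O}(V,V^n)$ is perfect.

By \eqref{rees}, $\V_O$ comes from a filtration on $\V$ compatible with composition and $\otimes$. Let $\V_0$ be the associated graded category. Then $\V_O/t=\V_0\otimes R_0$, with the constraints defined over $R_0$. Evaluation at $m=0$ makes $\V_0$ a ribbon category over $k$.

\subsection{\sc The limit category}
\begin{prop}\label{limit}
The additive Karoubi envelope of the objects $V^n$, $n\ge1$, of $\V_0$ is the category of projectives in a finite ribbon category $\B_0$. The M\"uger centre of $\B_0$ is semisimple. If $\B_0$ has {\rm (F)}, then so does $\B$.
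\end{prop}
\begin{proof}
Lemma \ref{split} applies to $\V_0$, and so to its additive Karoubi envelope. Let $Q$ be a sum of positive powers of $V$ which is a projective generator of $\B$. The Rees construction of the filtration is a flat family over $k[[t]]$, with special fibre $\V_0$ and generic fibre $\V\otimes k((t))$. Idempotents lift, so $\Hom(Q,Y)\ne0$ for each nonzero object $Y$ of the envelope.

Given such a $Y$, let $g\colon(Q\otimes V)^{\oplus r}\to Y$ be given by a basis of $\Hom(Q\otimes V,Y)$. The morphism $g\otimes\id_V$ is split, and its cokernel receives no nonzero map from $Q$. So it is a split epimorphism. By adjunction every morphism $Y'\otimes V\to Y$ lifts through $g$. As $Y$ is a summand of some $Y'\otimes V$, the morphism $g$ splits.

Thus we have an ideal of splitting objects with finitely many indecomposables. By [BEO, \S2], such an ideal is the category of projectives of a finite multitensor category $\B_0$, whose unit is the module $\Hom(-,\one)$. The braiding and twist extend to $\B_0$. The object $V$ is simple, since nonzero maps from projectives to it split. Tensoring by $V$ is faithful, so the unit is simple too.

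The number $\FP(V)$ is the same as in $\B$, being the growth rate of the morphism spaces. The character $X\mapsto C(X)_V$ of $\B_0$ takes this value on the generator $V$, so it equals $\FP$ by the Perron-Frobenius theorem. Hence a nonzero transparent object $X$ has $\dim X=C(X)_V\ne0$. This applies to the projectives of the M\"uger centre, which is therefore semisimple.

Finally, suppose that $\B_0$ has (F). Over $k[[t]]$, consider the algebra $\End(Q\otimes V)$ and the module $\one_t=\Hom(Q\otimes V,\one)$. By evenness, $\Ext^\bullet(\one_t,\one_t)$ is free over $k[[t]]$, with reduction $\Ext^\bullet_{\B_0}(\one,\one)$. For a lattice $Y_t$ in a module over the generic fibre, $\Ext^\bullet(\one_t,Y_t)/t$ embeds in the noetherian module $\Ext^\bullet_{\B_0}(\one,Y_t/t)$. Nakayama's lemma, applied in each degree, gives (F) for the generic fibre.
\end{proof}

\begin{lemma}
The skein systems $\W^s$ satisfy $(*)$.
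\end{lemma}
\begin{proof}
The splittings of $g$ lift to $\V_O$, because the filtration is finite. By Example \ref{skein}, the generating section therefore spans a finitely generated subsystem $\Lambda'\subset\W^s_R$ over $\V_O$. It is $\sigma$-stable and spans the stalks for each $m$, so it is a lattice.

In $\V_R$ the logarithm of the unipotent part of the twist of $V^2$ is $t^2N_{V^2}$. The morphism $t^{2d}N_{V^2}^{d+1}$ is bounded on $T$, as the jumps lie in $[-d,d]$. So $(t^2N_{V^2})^{d+1}$ vanishes on $\Lambda'/t\Lambda'$, which contains all the constituents of $\W^s_n$.
\end{proof}

\section{\sc The limit category is Koszul}
\subsection{\sc Pure systems}
Let $\W$ be $T$ or one of the $\W^s$. Then $\overline\W=\Lambda/t\Lambda$ is a system over $\V_O/t$, and each $\overline\W_n$ is pure of weight $0$.

The category $\B_0$ consists of modules over a graded algebra, a morphism of degree $a$ having weight $-a$. Extending $\overline\W$ by right exactness, we may label points by arbitrary graded objects of $\B_0$, and we still get unions of Weil sheaves. We write $X\langle w\rangle$ for the shift which lowers weights by $w$. We always keep one further point labelled by $V$. Then $\overline\W$ is exact in each label, because tensoring by $V$ splits exact sequences.

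\begin{lemma}\label{simple}
The simple objects of $\B_0$ can be graded, independently of $\W$, so that $\overline\W$ is pure of weight $0$ whenever all labels are simple.
\end{lemma}
\begin{proof}
Realize $P_L$ as a graded summand of some $V^r$, taken at an ordinary point. Let $d_L$ be maximal with $N^{d_L}\ne0$ on $P_L$. We use induction on the number of labels other than $V$. The sheaf $\overline\W(P_L,\dots)$ is a summand of the specialization of a pure sheaf of weight $0$. By (W2), its quotient by $\ker N^{d_L}$ is pure of weight $d_L$. So is the further quotient given by the top of $P_L$. Shift the grading of this top by $d_L$.
\end{proof}

Say that a graded extension of $L$ by $L'\langle w\rangle$ has {\it degree} $w$. We shall show that $\Ext^j(L,L')$ is concentrated in degree $j$.

\subsection{\sc The lower bound}
For $Y\in\B_0$, let $Y^{\rm tr}$ be its largest transparent subobject. Let $I_n(Y)\subset Y\otimes V^n$ be the subobject fixed by the free group of braids which move $Y$ around the other strands.

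\begin{lemma}\label{ergodic}
The numbers $a_n=\FP(I_n(Y))/\FP(V)^n$ converge to $\FP(Y^{\rm tr})$.
\end{lemma}
\begin{proof}
We have $Y^{\rm tr}\otimes V^n\subset I_n$. Braiding the first copy of $V$ to the left of $Y$ identifies $I_{n+1}$ with the kernel of $(M_{V,Y}-1)\otimes\id$ on $V\otimes I_n$. So $a_n$ decreases. Let $J$ be the image of this map.

The morphism $Y\to V\otimes V\otimes Y$ adjoint to $M_{V,Y}-1$ has kernel $Y^{\rm tr}$, since $V$ generates $\B_0$. Hence $I_n/(Y^{\rm tr}\otimes V^n)$ embeds in $V\otimes J$. This gives
$$0\le a_n-\FP(Y^{\rm tr})\le\FP(V)^2(a_n-a_{n+1}),$$
and the right-hand side tends to $0$.
\end{proof}

\begin{prop}\label{lower}
The group $\Ext^1(L,L')$ is concentrated in degrees $\ge1$.
\end{prop}
\begin{proof}
Let $0\to L'\langle w\rangle\to X\to L\to0$ be exact, with $w\le0$. The sheaf $\overline T(X,L^*,V,\dots,V)$ is an extension of pure sheaves in which the weight of the subsheaf is at least that of the quotient. By (W1) it is a semisimple local system. So is its quotient at $m=0$, which is $\Hom_{\B_0}(V,X\otimes L^*\otimes V^n)$.

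Since $\Hom(V^r,-)=\Hom(V,-\otimes V^{r-1})$, it follows that $\FP(I_n(-))$ is additive on our sequence tensored with $L^*$. By Lemma \ref{ergodic}, the map $(X\otimes L^*)^{\rm tr}\to(L\otimes L^*)^{\rm tr}$ is onto. The M\"uger centre is semisimple, so the coevaluation $\one\to L\otimes L^*$ lifts to $X\otimes L^*$. Thus the extension splits.
\end{proof}

Consequently the basic algebra of $\B_0$ is non-negatively graded and semisimple in degree $0$, and $\Ext^j(L,L')$ lies in degrees $\ge j$.

\subsection{\sc The upper bound}
Let $U$ be the fibre product over $S_s$ of $n+1$ copies of $\Sigma_s\setminus(x\cup y)$, stratified by its diagonals. In low degrees it behaves like a proper variety.

\begin{lemma}\label{lefschetz}
If $\F$ is a Weil sheaf on $U$ of weights $\le0$, constructible for this stratification, then $H^j(U,\F)$ has weights $\le j$ for $j<s-2n$.
\end{lemma}
\begin{proof}
We work in characteristic $p_i$. There the line bundle $\omega_{\Sigma_s/S_s}(x+y)$ is semi-ample, by Keel's theorem [Ke, Theorem 0.4]. A power of it defines a map $\Sigma_s\to\mathbb{P}^r$ which contracts $x$ and $y$ to points and has finite fibres elsewhere.

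The strata of $U$ are smooth, affinely embedded and of dimension $\ge s$, so $\F\in{}^pD^{\ge s}$. Let $f\colon U\to\mathbb{P}^r$ be given by the first coordinate. Its fibres have dimension $\le n$, so $Rf_*\F\in{}^pD^{\ge s-n}$ [BBD, 4.2.4]. By Artin vanishing and generic base change, restriction to the preimage of a general hyperplane is injective on $H^j$ for $j<s-n$. The restricted sheaf lies in ${}^pD^{\ge s-1}$.

Repeat this for each of the $n+1$ coordinates. The hyperplanes miss the images of $x$ and $y$, so we arrive at a proper variety. Apply (W3).
\end{proof}

\begin{theorem}\label{koszul}
The category $\B_0$ is equivalent to the category of modules over a Koszul algebra.
\end{theorem}
\begin{proof}
Let $0\ne\xi\in\Ext^j(L,L')$ have degree $w$. We must show $w\le j$. Choose $n>j$ and $s>j+2n$. Put $\overline\W=\overline\W{}^s$ and $\widetilde U=U\times_{S_s}\widetilde S_s$.

\smallskip
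{\it Step 1: a sheaf of natural transformations.} Label $y$ by $V$, and $x$ by a graded object $X$. For $r$ further distinct points we get a functor $\overline\W(X,V,Z_1,\dots,Z_r)$ of projective labels $Z_i$. Let $\Nat_r(X,Y)$ be the local system of $R_0$-linear natural transformations from this functor to the one for $Y$. Natural transformations commute with twists, so tangent vectors at the $r$ points are not needed.

Substituting tensor products for the $Z_i$ embeds $\Nat_r$ in the specialization of $\Nat_{n+1}$, and the image is invariant under the local braid groups. So there is a constructible subsheaf $\F(X,Y)$ of the direct image of $\Nat_{n+1}$ on $\widetilde U$, whose stalk at a point with $r$ distinct coordinates is $\Nat_r(X,Y)$. Its definition is invariant under $\sigma$, so it is a union of constructible Weil sheaves. It is exact in $Y$: moving $x$ next to $y$, we see that each stalk is an additive functor of $Y\otimes V$.

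Represent $\xi$ by a graded Yoneda extension, and apply its connecting maps to $\id\in H^0(\widetilde U,\F(L,L))$. We get a $\sigma$-invariant class
$$[\xi]\in H^j\bigl(\widetilde U,\F(L,L'\langle w\rangle)\bigr).$$

\smallskip
{\it Step 2: weights.} Take all $Z_i$ equal to $\bigoplus P_{L''}$. By Lemma \ref{simple} and Proposition \ref{lower}, $\overline\W(L,V,Z_1,\dots,Z_r)$ has weights $\le0$, and it is generated over the endomorphisms of the $Z_i$ by its part of weight $0$. So $\F(L,L')$ has weights $\le0$.

Its monodromy along the fibres $\mathbb{G}_m^2$ of $\widetilde U\to U$ is scalar, so its $i$-th direct image on $U$ has weights $\le2i$, and $i\le2$. By Lemma \ref{lefschetz}, the group containing $[\xi]$ has weights $\le j+2-w$. Hence $w\le j+2$, provided that $[\xi]\ne0$.

\smallskip
{\it Step 3: restriction to a simplex.} Evaluate at $m=0$. In one fibre choose a disc containing $x$ and $y$, and in it a simple loop $\gamma$ surrounding $x$ only. For points on or inside $\gamma$ our system has the form $\Hom(\one,Z_0\otimes\dots\otimes Z_r\otimes X\otimes P)$. Here $P\ne0$ is the projective object determined by the nonzero exact functor $\overline\W(-,V)$.

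Map the simplex $\Delta^n=\{0\le t_1\le\dots\le t_n\le1\}$ to $\widetilde U$ by $(\gamma(0),\gamma(t_1),\dots,\gamma(t_n))$. The pullback of $\F(X,Y)$ is constant on open faces. By Yoneda's lemma in the variable $Z_0$, its stalk on a face of dimension $r$ is
$$C^r=\Nat\bigl(Z_1\otimes\dots\otimes Z_r\otimes X\otimes P,\ Z_1\otimes\dots\otimes Z_r\otimes Y\otimes P\bigr).$$
The maps between adjacent faces are as follows. The first tensors with $\id_{Z_1}$, and the middle ones fuse neighbouring points. The last one fuses the last point with $Z_0$ after a turn around $x$, and is given by the half-braiding of $X\otimes P$ which passes over $X$ and under $P$.

So $C^\bullet$ is the Davydov-Yetter complex with coefficients $G(X\boxtimes P)$ and $G(Y\boxtimes P)$, where $G\colon\B_0\boxtimes\B_0^{\rm rev}\to\Z(\B_0)$ is the canonical functor. Its cohomology is $\Ext$ in $\Z(\B_0)$ relative to $\B_0$ [FGS]. This is the absolute $\Ext$, because $X\otimes P$ is projective in $\B_0$.

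The cohomology of our sheaf on $\Delta^n$ is the derived limit over the faces. This is the $n$-th partial totalization of $C^\bullet$ [Lu, 1.2.4.17], which computes $H^j(C^\bullet)$ for $j<n$. All these identifications commute with connecting maps in $Y$. So $[\xi]$ restricts to $G(\xi\boxtimes\id_P)$.

\smallskip
{\it Step 4: $G$ is injective on $\Ext$.} Let $\E$ be the M\"uger centre of $\B_0$, a fusion category. The centralizer of the image of $G$ is $\B_0\cap\B_0^{\rm rev}=\E$. By the double centralizer theorem [Shi2], $G$ is surjective onto the centralizer $\E'\subset\Z(\B_0)$. The latter is a sum of blocks, cut out by encircling with the Kirby colour of $\E$.

Let $G^r$ be the right adjoint. Then $\Ext^\bullet(GY,GY')=\Ext^\bullet(Y,Y'\otimes G^r\one)$. A morphism in $\Z(\B_0)$ from an object of $\B_0$ to an object of $\B_0^{\rm rev}$ has transparent image, so $G^r\one\in\E\boxtimes\E$. Hence $\one\to G^r\one$ splits, and $G$ is injective on $\Ext$. Thus $[\xi]\ne0$ and $w\le j+2$.

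\smallskip
{\it Step 5: removing the constant.} Steps 1--4 used only the positivity of the grading, purity for simple labels, and semisimplicity of the M\"uger centre. They apply equally to $\B_0^{\boxtimes r}$, with the systems $\overline\W{}^{\otimes r}$ and the class $\xi^{\boxtimes r}\ne0$. So $rw\le rj+2$ for all $r$, and $w\le j$.
\end{proof}

\section{\sc Koszul braided categories and the Gerstenhaber-Schack cohomology}
\subsection{\sc Some homological algebra}
\begin{prop}\label{fg}
A braided finite tensor category which is Koszul as an abelian category has property {\rm (F)}.
\end{prop}
\begin{proof}
Let $X$ be the sum of the simple objects, $E=\Ext^\bullet(X,X)$, and $H=\Ext^\bullet(\one,\one)=eEe$. The algebra $H$ maps to the graded centre of $E$. By [BGS], $E$ is generated by $E^0$ and $E^1$ and has finite global dimension.

\smallskip
{\it Step 1: a polynomial identity.} Regard $f_1,\dots,f_n\in E^{\rm ev}$ as classes in $\Ext^\bullet(\one,X\otimes X^*)$. Thanks to the braiding, their product in the order $\pi\in S_n$ is $\mu_\pi\circ(f_1\otimes\dots\otimes f_n)$, where $\mu_\pi\colon(X\otimes X^*)^n\to X\otimes X^*$ does not depend on the $f_i$. The dimension of this space of morphisms grows at most exponentially. So the $n!$ morphisms $\mu_\pi$ are linearly dependent for large $n$, and $E^{\rm ev}$ satisfies a polynomial identity.

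\smallskip
{\it Step 2: acyclic complexes.} Let $\mathcal{K}$ be the homotopy category of complexes of injective ind-objects. For $K\in\mathcal{K}$, let $\Psi(K)$ be the graded $E$-module $H^\bullet\Hom(X,K)$. It vanishes only if $K=0$ [Kr]. Call a graded $E$-module {\it torsion} if each element is killed by some $E^{\ge r}$.

Let $X_r$ be the part in degrees $\ge r$ of the minimal injective resolution of $X$. Then $\Psi(X_r)=E^{\ge r}$. If $K$ is acyclic, then $\Hom^\bullet(X_r,K)=\Psi(K)$, since injectives are projective. The universal coefficient spectral sequences converge, and in the limit they give
\begin{equation}\label{ss}
\varinjlim_r\Ext^\bullet_E(E^{\ge r},\Psi(K))\Longrightarrow\Psi(K).
\end{equation}
The left-hand side vanishes on torsion modules, as $E^{\ge r}$ has a finite linear resolution. So an acyclic $K$ with $\Psi(K)$ torsion is zero. Applying this to the cone of a homotopically projective resolution, we see that any $K$ with $\Psi(K)$ torsion is homotopically projective.

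\smallskip
{\it Step 3: periodic modules.} Fix an even period. We consider periodic complexes of injectives of finite length, and periodic graded $E$-modules with finite-dimensional components. Let $S$ be a simple periodic module which is not torsion. Koszul duality gives a periodic complex $K_0$ with linear differential and $\Psi(K_0)=S$. Its homology is $\Tor^E_\bullet(S,E^0)$. Since the basic algebra is self-injective, this is also $\Ext^\bullet_E(E^0,S)$, up to regrading. We claim that $K_0$ is acyclic.

Suppose a periodic complex $K_i$ has been constructed. On each non-torsion composition factor of $\Psi(K_i)$ some homogeneous $f\in E^{>0}$ is not nilpotent, by Levitzki's theorem. We may assume that its degree is a multiple of the period. Then $f$ acts on $K_i\otimes X^*$ in the periodic homotopy category. Let $Y_f$ be the Fitting summand on which it is invertible. As $f$ acts by zero on homology, $Y_f$ is acyclic.

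Let $K_{i+1}$ be the cone of the adjoint map $\bigoplus_fY_f\otimes X\to K_i$. The map $K_i\to K_{i+1}$ is a quasi-isomorphism. It kills the part of $\Psi(K_i)=\Hom^\bullet(\one,K_i\otimes X^*)$ on which $f$ is invertible, so the image of $\Psi(K_i)$ in $\Psi(K_{i+1})$ is torsion. Hence the homotopy colimit $K_\infty$ has torsion $\Psi$, and is homotopically projective by Step 2. It is then a summand of $K_0$. But $S$ has no torsion, so $K_\infty=0$. This proves the claim.

Thus $\Ext^\bullet_E(E^0,S)=0$, and $\varinjlim\Ext_E^\bullet(E^{\ge r},S)=S$. Comparing dimensions in \eqref{ss}, we find that for any periodic acyclic $K$ the module $\Psi(K)$ has no torsion composition factor.

\smallskip
{\it Step 4: finite generation.} Suppose that $E/H^{>0}E$ is infinite-dimensional. Its even part is a finitely generated PI algebra. By Shirshov's theorem it has a homogeneous non-nilpotent element of positive degree, and by the Amitsur-Procesi theorem this element is not nilpotent on some finite-dimensional module (see [Ro]). Inducing and tensoring with Laurent polynomials, we obtain a simple periodic non-torsion $E$-module $S$ killed by $H^{>0}$.

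With $K_0$ as above, $K=K_0\otimes X^*$ is acyclic and $\Psi(K)e=S$. So $\Psi(K)$ has a composition factor $S'$ with $S'e\ne0$, and by Step 3 it is not torsion. Then $S'=S'eE^{>0}$, so $S'e=S'eH^{>0}$. But $H^{>0}$ kills $\Psi(K)e$, a contradiction.

Hence $E$ is a finite $H$-module. By the Artin-Tate lemma $H$ is finitely generated. Induction on the length shows that each $\Ext^\bullet(\one,Y)$ is finite over $H$.

\smallskip
{\it Step 5: evenness.} The following argument is standard (compare [SZ]). Replace $E$ by its block containing $e$. The projectives of this block have a common Loewy length $D+1$ [MV]. So $\Ext^i_E(E^0,-)$ and $\Tor^E_{D-i}(-,E^0)$ vanish together, and the local cohomology of $E$ is concentrated in degree $D$. Hence $E$ is free over a central polynomial subalgebra $Z$ in $D$ variables.

The module $\Hom_Z(E,Z)$ also has depth $D$, so it is projective. Therefore $E\otimes_Z\operatorname{Frac}Z$ is self-injective and of finite global dimension, that is, semisimple. So $E$ and $H=eEe$ are semiprime. An element of odd degree in the graded commutative algebra $H$ generates an ideal of square zero, and must vanish.
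\end{proof}

\subsection{\sc Proofs of the theorems}
\begin{proof}[Proof of Theorem A]
By Theorem \ref{koszul} and Proposition \ref{fg}, $\B_0$ has property (F). By Propositions \ref{limit} and \ref{frob}, so does every Steinberg pair. Apply Proposition \ref{reduction}.
\end{proof}

\begin{proof}[Proof of Theorem B]
The braided category $\Tetra(A)$ is equivalent to the category of modules over the double $D(A)$ [Sch]. So the first statement follows from [Tai] and Theorem A.

A first order deformation of $A$ is a cocycle of degree $3$ in the complex $\bigoplus_{m,n\ge0}\Hom(A^{\otimes m},A^{\otimes n})$, with components in bidegrees $(2,1)$ and $(1,2)$. As $H^3_{\rm GS}(A,A)=0$, it is the coboundary of some
$$(a,f,b)\in\Hom(A^{\otimes2},k)\oplus\Hom(A,A)\oplus A^{\otimes2}.$$
The components in bidegrees $(3,0)$ and $(0,3)$ vanish, so $a$ and $b$ are 2-cocycles. Thus $a$ is an infinitesimal twist of the product, $b$ is one of the coproduct, and $f$ is an infinitesimal isomorphism. This is the second statement.

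Each of these three operations changes the quasitriangular Hopf algebra $D(A)$ by an isomorphism and a twist. Let $Y$ be an irreducible subvariety of the variety of Hopf algebra structures on a fixed vector space. In characteristic zero, a subvariety everywhere tangent to the orbits of an algebraic group lies generically in one orbit, by Rosenlicht's theorem.

Apply this first to the algebra structures of the doubles. After an \'etale base change over an open part of $Y$, they become a fixed algebra $D$. Apply it next to the group $\operatorname{Aut}(D)\ltimes(D\otimes D)^\times$, acting on the quasitriangular quasi-bialgebra structures on $D$. We find that the braided category $\Tetra(A)$ is constant on a dense open subset of $Y$. Noetherian induction gives the last statement.
\end{proof}

\end{document}
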